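\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Spec}{Spec}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\bA{\mathbb{A}}
\def\cO{\mathcal{O}}
\def\cK{\mathcal{K}}
\def\cH{\mathcal{H}}
\def\tX{\widetilde{X}}
\def\tS{\widetilde{\Sigma}}
\def\DB{\underline{\Omega}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}

\title{Rational equivalence of curves on rational threefold singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,0)$ be a rational singularity of a complex algebraic threefold, not necessarily isolated. We prove that two curve germs on $(X,0)$ are rationally equivalent if and only if their links are homologous in the link of $(X,0)$. In particular, the Chow group of curves of the local ring is a finite group, computed from the topology of a resolution, and its Grothendieck group is finitely generated. If the singularity is isolated, the class of a module is determined by its rank and its Chern classes on the link.

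The proof uses the recent solution of Bloch's conjecture for surfaces with $p_g=0$. This cannot be avoided, since for cones the statement implies that conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Consider a normal complex singularity $(X,0)$ with link $\Sigma$, and a curve germ $(C,0)$ on it. A basic problem is to decide which analytic properties of $C$ are determined by the topology of its embedding.

For a rational surface singularity the first answer goes back to Mumford and Lipman \cite{Mum61,Lip}: the group of curves modulo linear equivalence is the finite group $H=H_1(\Sigma,\ZZ)$. The finer theory rests on this fact. For instance, Cogolludo-Agust\'in, L\'aszl\'o, Mart\'in-Morales and N\'emethi \cite{CLMN} attach to each $h\in H$ a minimal generic curve, unique up to linear equivalence, and compute its delta invariant from the resolution graph.

In this article we prove the theorem of Mumford and Lipman for curves in dimension three. Here a curve is not a divisor. Linear equivalence becomes rational equivalence, and the class group becomes the Chow group $A_1(R)$ of one-cycles of the local ring $R$. The exponential sequence, which settles the case of surfaces, gives no access to this group, and Chow groups in codimension two are often enormous \cite{Mum68}.

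Our main result, Theorem~\ref{thm:main}, says that \emph{on any rational threefold singularity the map
\[
A_1(R)\longrightarrow H_1(\Sigma,\ZZ),\qquad C\mapsto [C\cap\Sigma],
\]
is injective}. Its image is a finite group $L'/L$, described by intersection numbers on a resolution just as for surfaces. It follows that \emph{the Grothendieck group $G_0(R)$ of finitely generated modules is finitely generated}. We do not assume that the singularity is isolated, quasi-homogeneous, $\QQ$-Gorenstein or log terminal. The statement about $G_0(R)$ is false in dimension four.

Finite generation of $G_0(R)$ was known for special classes, such as quotient singularities \cite{HMW,PS}. Its relation with rationality was studied in \cite{DITV}, for surfaces and for cones. Kurano \cite{Kur} proved in great generality that $G_0(R)$ is finitely generated modulo numerical equivalence. For one-cycles on regular schemes over a henselian discrete valuation ring there are results with finite coefficients \cite{SS,EW,KEW}. Among them, the study of the cycle map by Esnault and Wittenberg \cite{EW} is the closest to our theorem. Finite coefficients do not see divisible subgroups, and eliminating these is our main task. Recently Burke, Popa and Shen \cite{BPS} have applied Hodge theory and Bloch's conjecture to the related problem of computing negative $K$-groups.

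The proof has three steps. First, a cycle on a resolution is determined by its restriction to the \emph{reduced} exceptional fibre $E$. We obtain this from the comparison of $K$-theory with cyclic homology in \cite{CHSW,CHW}. Second, up to a finite group the cycle is determined by its restrictions to the components of $E$. These are surfaces with $p_g=0$, and Bloch's conjecture for them gives the finiteness of $A_1(R)$. Third, we identify this finite group by the method of Bloch and of \cite{CTSS} for torsion cycles in codimension two.

For surfaces of general type we quote Bloch's conjecture from the recent preprint \cite{OAI}. It is used once, in \S\ref{ss:finite}. Section~\ref{sec:resolution} does not depend on it, and neither does the main theorem when no component of $E$ is of general type.

Section~\ref{sec:prelim} fixes the notation and collects what we need from Hodge theory and $K$-theory. Section~\ref{sec:cones} treats cones, which show how far the result can be expected to hold. In section~\ref{sec:resolution} we describe the one-cycles on a resolution (Theorem~\ref{thm:res}). The main theorem and its consequences are stated in section~\ref{sec:main}, and section~\ref{sec:proof} contains its proof.

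\section{Preliminaries}\label{sec:prelim}

\subsection{Topological invariants of threefold singularities}

\subsubsection{\bf Local rings and resolutions}\label{sss:setup}
Except in section~\ref{sec:cones}, $(X,0)$ is the germ of a normal complex algebraic threefold with a \emph{rational} singularity: $R^i\pi_*\cO_{\tX}=0$ near $0$ for $i>0$, where $\pi:\tX\to X$ is a resolution. Recall that every isolated analytic singularity is algebraic \cite{Art}. We take $X$ affine and shrink it when needed.

The letter $R$ denotes any of the three rings
\[
R^h\subset R^{an}\subset \widehat R,
\]
the henselian, the analytic and the complete local ring of $(X,0)$. The Chow group $A_i(R)$ is generated by the integral closed subschemes of dimension $i$ of $X_R:=\Spec R$. The relations are the divisors of rational functions on those of dimension $i+1$.

Put $Z={\rm Sing}(X)\cup\{0\}$, so that $\dim Z\le 1$. We choose $\pi$ projective, an isomorphism over $X\setminus Z$, and such that
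\[
D=\pi^{-1}(Z)_{red}\quad\text{and}\quad E=\pi^{-1}(0)_{red}=\textstyle\bigcup_{v\in V}E_v
\]
are simple normal crossing divisors. We may assume that all fibres other than $E$ have dimension at most one. A subscript $R$ indicates base change to $X_R$. The scheme $\tX_R$ is regular, and its reduced closed fibre is $E$.

Let $E^{[1]}$, $E^{[2]}$, $E^{[3]}$ be the disjoint unions of the components, of the double curves and of the triple points of $E$. Let $\Delta$ be the dual complex of $E$. We order $V$, and restriction from $E^{[i]}$ to $E^{[i+1]}$ always means the alternating sum of the restrictions.

\subsubsection{\bf The link and the lattices}\label{sss:link}
Let $\Sigma$ be the intersection of $X$ with a small sphere around $0$. Let $T\subset\tX$ be the preimage of the corresponding ball, and $\tS=\partial T=\pi^{-1}(\Sigma)$. Then $T$ retracts onto $E$, and $\tS$ is a closed oriented $5$-manifold. It equals $\Sigma$ if the singularity is isolated.

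In general, by rationality, the fibres of $\tS\to\Sigma$ are points or connected curves with $H_1=0$. The Leray spectral sequence gives $H^1(\Sigma,A)=H^1(\tS,A)$ for every abelian group $A$. Hence $H_1(\tS,\ZZ)=H_1(\Sigma,\ZZ)$. By duality, the cohomology sequence of $(T,\tS)$ with integral coefficients reads
\begin{equation}\label{eq:top}
H_3(E)\to H^3(E)\to H^3(\tS)\xrightarrow{\ \partial\ } H_2(E)\to H^4(E)\to H_1(\Sigma)\to H_1(E).
\end{equation}
Set $L'=H^4(E,\ZZ)=\ZZ^V$. Let $L\subset L'$ be the image of $H_2(E,\ZZ)$, which consists of the vectors $(a\cdot E_v)_{v\in V}$. We define
\begin{equation}\label{eq:H}
H:=L'/L\cong\ker\big(H_1(\Sigma,\ZZ)\to H_1(E,\ZZ)\big).
\end{equation}
By the negativity lemma \cite[Lemma 3.39]{KM}, no nonzero divisor $\sum a_vE_v$ has degree zero on all curves in $E$. Therefore \emph{the curves in $E$ span a subgroup of finite index of $L'$}. In particular $H$ is finite.

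\subsection{Hodge theoretic consequences of rationality}
The two lemmas below are known to experts. We include the proofs in the form that we need.

\begin{lemma}\label{lem:hodge}
\mbox{}
\begin{enumerate}
\item[(a)] $p_g(E_v)=0$ for all $v$, and $H_2(E,\QQ)$ is spanned by algebraic curves.
\item[(b)] $H^1(\Delta,\QQ)=H^2(\Delta,\QQ)=0$.
\item[(c)] The map $H_3(E,\QQ)\to H^3(E,\QQ)$ of \eqref{eq:top} is an isomorphism. It coincides with the map $\bigoplus_vH^1(E_v,\QQ)\to\bigoplus_wH^3(E_w,\QQ)$ given by the Gysin maps to $T$ followed by restriction.
\item[(d)] The restriction $\Pic(E^{[1]})\to\Pic(E^{[2]})$ has finite cokernel and finitely generated kernel.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that ${\rm Gr}^W_qH^{p+q}(E,\QQ)$ is the $p$-th cohomology of the complex
\begin{equation}\label{eq:row}
H^q(E^{[1]},\QQ)\to H^q(E^{[2]},\QQ)\to H^q(E^{[3]},\QQ),
\end{equation}
placed in degrees $0,1,2$. By rationality and the exponential sequence, $H^1(E,\ZZ)=0$, and $H^2(E,\ZZ)$ is generated by Chern classes of line bundles. So $H^2(E,\QQ)$ is pure of type $(1,1)$. This gives (b), and shows that the first map of \eqref{eq:row} is bijective for $q=1$.

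The spaces $H^{2,0}(E_v)$ lie in ${\rm Gr}^W_2H^2(E,\CC)$, so they vanish. By purity $\bigoplus H_2(E_v,\QQ)$ maps onto $H_2(E,\QQ)$. Now (a) follows from the Lefschetz theorem on $(1,1)$-classes.

Over $X\setminus\{0\}$ the map $\pi$ is semismall. By the decomposition theorem \cite{BBD}, $R\pi_*\QQ[3]$ is therefore, near $0$, the direct sum of a complex supported at $0$ and of unshifted intersection complexes with supports of positive dimension. At $0$ the latter have neither stalk nor costalk cohomology in degree zero. So in this degree the map from the costalk to the stalk of $R\pi_*\QQ[3]$ is bijective. This is the map $H^3_E(\tX,\QQ)=H_3(E,\QQ)(-3)\to H^3(E,\QQ)$.

Its source has weights $\ge3$ and its target has weights $\le3$, so both are pure. Hence $H^3(E,\QQ)=\bigoplus H^3(E_v,\QQ)$, and dually for $H_3$. This proves (c).

Purity of $H^3(E,\QQ)$ also means that the first map of \eqref{eq:row} is onto for $q=2$. Thus the map in (d) has finite cokernel on N\'eron--Severi groups, by (a). On $\Pic^0$ it is an isogeny, by the case $q=1$. This proves (d).
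\end{proof}

Let $\DB^p_X$ denote the $p$-th Du Bois complex of $X$, that is, the derived direct image of $\Omega^p$ from a cubical hyperresolution. The next argument is of the kind used in \cite{vSS,MOP}.

\begin{lemma}\label{lem:DB}
Near $0$ one has $\cH^q(\DB^p_X)=0$ for all $q>p$.
\end{lemma}

\begin{proof}
The case $p=0$ is the theorem that rational singularities are Du Bois \cite{Kov}. Put $\mathcal E^{p,q}=R^q\pi_*\Omega^p_{\tX}(\log D)(-D)$. There is an exact triangle
\[
R\pi_*\Omega^p_{\tX}(\log D)(-D)\to\DB^p_X\to\DB^p_Z\xrightarrow{+1},
\]
and $\DB^p_Z$ is concentrated in degree zero because $\dim Z\le1$. So $\cH^q(\DB^p_X)=\mathcal E^{p,q}$ for $q\ge2$. In particular $\mathcal E^{0,2}=0$. Moreover $\mathcal E^{p,q}=0$ for $q\ge3$, as the fibres of $\pi$ have dimension at most two. It remains to treat $\mathcal E^{1,2}$.

In the analytic topology, $\Omega^\bullet_{\tX}(\log D)(-D)$ resolves the extension by zero of the constant sheaf on $\tX\setminus D$. This sheaf vanishes along $E$. Hence the analytic stalks $\mathcal E^{p,q}_0$ form the first page of a spectral sequence converging to zero. Steenbrink's vanishing theorem \cite[Theorem 2]{Ste} says that $\mathcal E^{p,q}=0$ for $p+q>3$. So no nonzero differential leaves $\mathcal E^{1,2}_0$. The only one entering it comes from $\mathcal E^{0,2}_0=0$. Therefore $\mathcal E^{1,2}_0=0$.
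\end{proof}

\subsection{Cycles and $K$-theory}

\subsubsection{\bf Cycles of codimension two}\label{sss:codim2}
Let $Y$ be a regular integral separated noetherian scheme, and let $F^\bullet$ be the filtration of $K_0(Y)$ by codimension of supports. Then $F^2$ consists of the classes of rank zero and trivial determinant, and $\CH^2(Y)\cong F^2/F^3$. Indeed, in the coniveau spectral sequence the only differential that can hit $\CH^2(Y)$ starts from $\cO(Y)^*$, and units lift to $K_1(Y)$.

\subsubsection{\bf Homotopy $K$-theory}\label{sss:KH}
We use Weibel's homotopy $K$-theory spectrum $KH$ \cite{Wei}, for noetherian schemes of finite dimension. It agrees with $K$ on regular schemes, is insensitive to nilpotents, and commutes with filtered colimits of rings.

Suppose that $Y'\to Y$ is proper and is an isomorphism outside a closed subscheme $W\subset Y$ with preimage $W'$. Then by \cite{Cis}
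\begin{equation}\label{eq:descent}
KH(Y)\simeq KH(Y')\times_{KH(W')}KH(W),
\end{equation}
where the fibre product is taken in the homotopy sense.

For schemes of finite type over $\CC$, Corti\~nas, Haesemeyer, Schlichting and Weibel identify the fibre of $K\to KH$. It is, up to a shift by one, the fibre of the map from cyclic homology over $\QQ$ to its cdh-local version (\cite{CHSW}, \cite[Theorems 1.6 and 2.2]{CHW}). The cyclic homology of a ring vanishes in negative degrees. So for $Y$ \emph{affine}, with a cubical hyperresolution $Y_\bullet$, their theorem gives an exact sequence
\begin{equation}\label{eq:CHW}
K_0(Y)\to KH_0(Y)\to\bigoplus_{i\ge0}\mathbb H^{2i+1}\big(Y_\bullet,\Omega^{\le i}_{Y_\bullet/\QQ}\big).
\end{equation}

\subsubsection{\bf Motivic cohomology of weight two}\label{sss:MS}
For a smooth complex variety $Y$ write $M^i(Y,A)=H^i_{\mathcal M}(Y,A(2))$. Then $M^4(Y,\ZZ)=\CH^2(Y)$, and $M^3(Y,\ZZ)$ is the higher Chow group $\CH^2(Y,1)$. There are cycle maps $M^i(Y,A)\to H^i(Y^{an},A)$, compatible with the coefficient sequences and the localization sequences \cite{Blo}. By the theorem of Merkurjev and Suslin \cite{MS}, in the form given in \cite{GL}, \emph{the map $M^3(Y,\ZZ/m)\to H^3(Y^{an},\ZZ/m)$ is injective for every $m$}.

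\subsubsection{\bf Bloch's conjecture}
We write $\CH_0(S)_0$ for the group of zero-cycles of degree zero modulo rational equivalence.

\begin{thm}[\cite{BKL,OAI}]\label{thm:bloch}
If $S$ is a smooth connected projective complex surface with $p_g(S)=0$, then the Albanese map $\CH_0(S)_0\to\Alb(S)(\CC)$ is an isomorphism.
\end{thm}

Surfaces not of general type are treated in \cite{BKL}, and the general case in \cite{OAI}. A proof has also been announced by Guletski\u{\i}, see \cite[5.7]{HN}.

\section{Cones and the limits of the problem}\label{sec:cones}

Let $Y$ be a smooth projective variety of dimension $n-1\ge2$ with $H^1(Y,\cO_Y)=0$, and let $\mathcal L$ be an ample line bundle on it. Let $(X,0)$ be the vertex of the cone $\Spec\bigoplus_kH^0(Y,\mathcal L^k)$. Its resolution $\tX$ is the total space of $\mathcal L^{-1}$, with $E=Y$.

The restriction $\CH^2(\tX_R)\to\CH^2(Y)$ is onto, because $\tX_R$ retracts to $Y$. It induces a surjection
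\[
A_{n-2}(R)=\CH^2(\tX_R\setminus E)\longrightarrow \CH^2(Y)\big/\,c_1(\mathcal L)\cdot\Pic(Y).
\]
Since $\Pic(Y)$ is finitely generated, finite generation of $A_{n-2}(R)$ implies that of $\CH^2(Y)$. This classical observation (compare \cite{Kur,DITV}) has three consequences. Recall that $\CH_0(Y)_0$ is divisible.

\subsection{} \emph{Rationality cannot be dropped.} If $Y\subset\PP^3$ is a smooth quartic, then $\CH_0(Y)_0\ne0$ by \cite{Mum68}. So $A_1(R)$ is not finitely generated.

\subsection{}\label{ss:necess} \emph{Theorem~\ref{thm:bloch} cannot be avoided.} Let $Y$ be a surface with $p_g=q=0$; this includes every surface of general type with $p_g=0$. For $\mathcal L$ sufficiently ample the cone is rational. If $A_1(R)$ is finite, then $\CH_0(Y)_0$ is finitely generated and divisible, hence zero.

\subsection{} \emph{Finite generation of $G_0$ stops in dimension three.} The cone over a smooth cubic threefold $Y\subset\PP^4$ is rational. The homologically trivial part of $\CH^2(Y)$ maps onto the intermediate Jacobian, which has dimension five. So $A_2(R)\otimes\QQ$ has infinite dimension, and by Riemann--Roch so does $G_0(R)\otimes\QQ$.

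\section{One-cycles on the resolution of a rational singularity}\label{sec:resolution}

We return to the setting of \ref{sss:setup}.

\subsection{From $X$ to $\tX$}
Let $\eta=\Spec K$ be the generic point of a one-dimensional branch of $Z_R$. The normalization of this branch is the spectrum of a henselian discrete valuation ring with residue field $\CC$. In particular $K$ has trivial Brauer group. Let $\Gamma$ be the fibre of $D_R$ over $\eta$.

\begin{lemma}\label{lem:tree}
There are reduced closed subschemes $\Spec K=\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_s=\Gamma$, finite extensions $K_i/K$, and finite maps $\PP^1_{K_i}\to\Gamma_i$ which send $\infty$ into $\Gamma_{i-1}$ and $\bA^1_{K_i}$ isomorphically onto $\Gamma_i\setminus\Gamma_{i-1}$. In particular $\deg:\CH_0(\Gamma)\to\ZZ$ is an isomorphism.
\end{lemma}

\begin{proof}
By rationality, $\Gamma$ is geometrically a tree of smooth rational curves. The Galois group fixes a vertex or an edge of this tree. A fixed edge is a $K$-point. A fixed vertex is a conic over $K$, hence is $\PP^1_K$. In both cases we find a $K$-point $\Gamma_0$, which we take as the root of the tree.

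On each geometric component let $\infty$ be the point nearest to the root. It is fixed by the stabilizer of that component. We obtain the filtration by adding the Galois orbits of components in the order of their distance from the root. On $\PP^1_{K_i}$ every zero-cycle is equivalent to a multiple of $\infty$, which gives the last assertion.
\end{proof}

Through any point $p\in E$ there passes a \emph{curvette}: a closed subscheme $\gamma\subset\tX_R$, not contained in $D_R$, which is the spectrum of a discrete valuation ring with closed point $p$. To see this, take the closure $\gamma$ of a general regular curve in $\Spec\cO_{\tX_R,p}$. It is integral and finite over the henselian ring $R$, hence local. If $p$ is a smooth point of $E$, we can take $\gamma$ transversal to $E$.

\begin{lemma}\label{lem:A1}
\mbox{}
\begin{enumerate}
\item[(a)] $\CH^2(\tX_R)$ is the subgroup of $K_0(\tX_R)$ of classes of rank zero and trivial determinant.
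\item[(b)] $\pi_*$ induces an isomorphism $\CH^2(\tX_R)/{\rm im}\,\CH_1(E)\cong A_1(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every closed point of $\tX_R$ is the divisor of a uniformizer on a curvette. So $F^3K_0(\tX_R)=0$, and (a) follows from \ref{sss:codim2}.

Every integral curve in $X_R$ is the birational image of a curve in $\tX_R$. For a branch of $Z_R$ use the point $\Gamma_0$, and otherwise use the strict transform. So $\pi_*$ is onto.

Every relation in $A_1(R)$ lives on a surface, and lifts to the strict transform of that surface. Hence $\ker\pi_*$ is generated by cycles whose push-forward is zero as a cycle. These are sums of curves in $E$ and of closures of zero-cycles of degree zero on the curves $\Gamma$. By Lemma~\ref{lem:tree}, such closures are rationally equivalent to cycles in $E$.
\end{proof}

\subsection{Restriction to the reduced fibre}

By Popescu's theorem \cite{Pop}, applied to the regular homomorphism $R^h\to R$, the ring $R$ is a filtered colimit of smooth $R^h$-algebras. After henselizing these we get
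\begin{equation}\label{eq:popescu}
R=\varinjlim R_\alpha,\qquad R_\alpha\cong\cO^h_{X\times\bA^{k_\alpha},(0,0)}.
\end{equation}
Each $R_\alpha$ admits a local retraction $R_\alpha\to R^h$.

\begin{lemma}\label{lem:KH0}
$KH_0(R)=\ZZ$.
\end{lemma}

\begin{proof}
Let $Y$ be affine and \'etale over $X\times\bA^k$. The complex $\DB^p_Y$ is the pull-back of $\bigoplus_j\DB_X^{p-j}\boxtimes\Omega^j_{\bA^k}$. So Lemma~\ref{lem:DB} gives $H^q(Y_\bullet,\Omega^p_{/\CC})=0$ for $q>p$.

On smooth complex varieties, $\Omega^p_{/\QQ}$ has a natural finite filtration with quotients $\Omega^j_{\CC/\QQ}\otimes_\CC\Omega^{p-j}_{/\CC}$. Hence also $H^q(Y_\bullet,\Omega^p_{/\QQ})=0$ for $q>p$.

The group $\mathbb H^{2i+1}(Y_\bullet,\Omega^{\le i}_{/\QQ})$ is built from subquotients of the groups $H^{2i+1-p}(Y_\bullet,\Omega^p_{/\QQ})$ with $p\le i$, and all of these vanish. By \eqref{eq:CHW}, $K_0(Y)\to KH_0(Y)$ is onto.

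Passing to colimits, the same holds for each $R_\alpha$, and then for $R$. Finally $K_0(R)=\ZZ$ injects into $KH_0(R)$, as one sees by restricting to the closed point.
\end{proof}

\begin{prop}\label{prop:rigid}
The restriction $K_0(\tX_R)\to KH_0(E)$ is injective.
\end{prop}

\begin{proof}
For a scheme $W$ proper over $X_R$, with closed fibre $W_0$, let $\cK(W)$ be the homotopy fibre of $KH(W)\to KH(W_0)$. It suffices to show that $\pi_0\cK(\tX_R)=0$.

The functor $\cK$ satisfies \eqref{eq:descent}, since the hypothesis of \eqref{eq:descent} is stable under passage to closed fibres. So there is an exact sequence
\[
\pi_0\cK(X_R)\to\pi_0\cK(\tX_R)\oplus\pi_0\cK(Z_R)\to\pi_0\cK(D_R).
\]
The first group vanishes by Lemma~\ref{lem:KH0}, because $R\to\CC$ has a section. We claim that the last group vanishes too. If the singularity is isolated this is clear, as $D_R=E$.

In general, note that $\cK(W)=0$ whenever $W$ lies set-theoretically over $0$. By \eqref{eq:descent}, a proper map which is an isomorphism outside the closed fibre then induces an equivalence on $\cK$. Taking closures of graphs, we may therefore regard $\cK$ as a functor of projective schemes over the field $K$ of a branch of $Z_R$, by evaluating it on any proper model. In this sense $\cK(D_R)$ is the product of the $\cK(\Gamma)$ over all branches.

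If $K'/K$ is finite, with valuation ring $O'$, then $\cK(\Spec K')$ is the fibre of $K(O')\to K(\CC)$. Hence $\pi_0\cK(\Spec K')=0$. By the projective bundle formula, the restriction $\cK(\PP^1_{K'})\to\cK(\infty)$ has fibre $\cK(\Spec K')$. So Lemma~\ref{lem:tree} and \eqref{eq:descent} give fibre sequences
\[
\cK(\Spec K_i)\to\cK(\Gamma_i)\to\cK(\Gamma_{i-1}).
\]
By induction $\pi_0\cK(\Gamma)=0$, which proves the claim.
\end{proof}

\subsection{Restriction to the components}

\begin{prop}\label{prop:snc}
The kernel of $KH_0(E)\to\bigoplus_vK_0(E_v)$ is the finite group $H^1(\Delta,\CC^*)$.
\end{prop}

\begin{proof}
Applying \eqref{eq:descent} to the closed covering $E=\bigcup E_v$ we get a spectral sequence
\[
E_1^{p,-q}=K_q(E^{[p+1]})\Longrightarrow KH_{q-p}(E),\qquad p=0,1,2.
\]
The kernel in question is an extension of $E_2^{1,-1}$ by a quotient of $E_2^{2,-2}$.

The group $E_2^{2,-2}$ is the cokernel of $K_2(E^{[2]})\to K_2(E^{[3]})$. Using the classes that come from $K_2(\CC)$, we see that it is a quotient of $H^2(\Delta,\ZZ)\otimes K_2(\CC)$. Here the first factor is finite by Lemma~\ref{lem:hodge}(b), and the second is divisible. So $E_2^{2,-2}=0$.

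For a smooth connected projective variety $Y$ there is a natural splitting $K_1(Y)=\CC^*\oplus SK_1(Y)$, where $SK_1(Y)$ is the kernel of restriction to the generic point. Therefore
\[
E_2^{1,-1}=H^1(\Delta,\CC^*)\oplus{\rm coker}\big(SK_1(E^{[1]})\to SK_1(E^{[2]})\big).
\]
The first summand is finite by Lemma~\ref{lem:hodge}(b). We show that the second is zero.

On a smooth projective curve $Y$, the localization sequence shows that $SK_1(Y)$ is generated by the products $[\cO_p]\cdot\lambda$ with $p\in Y$ and $\lambda\in\CC^*$. Thus
\[
\Pic(E^{[2]})\otimes\CC^*\to SK_1(E^{[2]}),\qquad \mathcal L\otimes\lambda\mapsto([\mathcal L]-1)\cdot\lambda,
\]
is onto. So is $\Pic(E^{[1]})\otimes\CC^*\to\Pic(E^{[2]})\otimes\CC^*$, by Lemma~\ref{lem:hodge}(d) and the divisibility of $\CC^*$. Hence $SK_1(E^{[2]})$ is generated by the restrictions of the elements $([\mathcal L]-1)\cdot\lambda$ of $SK_1(E^{[1]})$, where $\mathcal L\in\Pic(E^{[1]})$.
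\end{proof}

\begin{thm}\label{thm:res}
Let $(X,0)$ be a rational threefold singularity.
\begin{enumerate}
\item[(a)] The restriction $r:\CH^2(\tX_R)\to\bigoplus_v\CH_0(E_v)$ is surjective. Its kernel is a subgroup of the finite group $H^1(\Delta,\CC^*)$.
\item[(b)] $\Pic(\tX_R)$ is finitely generated.
\item[(c)] The map $\CH^2(\tX_{R^h})\to\CH^2(\tX_R)$ is an isomorphism.
\end{enumerate}
\end{thm}

\begin{proof}
By Propositions~\ref{prop:rigid} and~\ref{prop:snc}, the kernel of $K_0(\tX_R)\to\bigoplus K_0(E_v)$ embeds into $H^1(\Delta,\CC^*)$. By Lemma~\ref{lem:A1}(a), so does the kernel of $r$. Each $\CH_0(E_v)$ is generated by points which are smooth on $E$, and these are restrictions of transversal curvettes. This proves (a).

A line bundle is determined by its class in $K_0$. So $\Pic(\tX_R)\to\Pic(E^{[1]})$ also has finite kernel. Its image lies in the kernel considered in Lemma~\ref{lem:hodge}(d), which gives (b).

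By Proposition~\ref{prop:rigid}, $K_0(\tX_{R^h})\to K_0(\tX_R)$ is injective. By \eqref{eq:popescu}, any $x\in K_0(\tX_R)$ comes from some $x_\alpha\in K_0(\tX_{R_\alpha})$. Pull $x_\alpha$ back along a retraction $R_\alpha\to R^h$. The resulting class has the same restriction to $E$ as $x$, so it maps to $x$ by Proposition~\ref{prop:rigid}. Thus the two groups $K_0$ agree. The same then holds for their subgroups of classes of rank zero and trivial determinant, which proves (c).
\end{proof}

\section{Curves on rational threefold singularities}\label{sec:main}

\subsection{The main theorem}
For a curve $C$ on $(X,0)$, choose a curve $\widetilde C\subset\tX_R$ mapping birationally onto it. By Lemma~\ref{lem:A1}(b), the class of the vector $(\widetilde C\cdot E_v)_v$ in $H=L'/L$ depends only on the rational equivalence class of $C$. We obtain a homomorphism
\[
h:A_1(R)\to H.
\]
If $C$ is analytic, this vector is the class of $\widetilde C$ in $H_2(T,\tS)=H^4(E)$. So under \eqref{eq:H} the element $h(C)$ is the homology class of the link $C\cap\Sigma$.

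\begin{thm}\label{thm:main}
Let $(X,0)$ be a rational singularity of a complex algebraic threefold, and let $R$ be its henselian, analytic or complete local ring. Then
\[
h:A_1(R)\longrightarrow L'/L\cong\ker\big(H_1(\Sigma,\ZZ)\to H_1(E,\ZZ)\big)
\]
is an isomorphism of finite groups. In particular, two curve germs on $(X,0)$ are rationally equivalent if and only if their links are homologous in $\Sigma$.
\end{thm}

\subsection{Consequences for modules}

\begin{cor}\label{cor:G0}
The Grothendieck group $G_0(R)$ of a rational threefold singularity is finitely generated.
\end{cor}

\begin{proof}
Filter $G_0(R)$ by dimension of supports. The graded pieces are quotients of the groups $A_i(R)$. The groups $A_3(R)$ and $A_0(R)$ are cyclic, and $A_1(R)$ is finite. The group $A_2(R)$ is a quotient of $\Pic(\tX_R)$, so Theorem~\ref{thm:res}(b) applies.
\end{proof}

Assume now that the singularity is isolated. A finitely generated $R^{an}$-module defines a coherent sheaf on a smooth punctured neighbourhood of $0$. So it has topological Chern classes $c_i\in H^{2i}(\Sigma,\ZZ)$.

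\begin{cor}\label{cor:chern}
On an isolated rational threefold singularity, an element of $G_0(R^{an})$ is determined by its rank and its Chern classes $c_1,c_2$ on the link.
\end{cor}

\begin{proof}
Let $U$ be the punctured spectrum of $R=R^{an}$. The class of the residue field is the push-forward of the class of a point of $\tX_R$, hence is zero. So $G_0(R)=K_0(U)$.

By the Whitney formula it is enough to consider $x\in K_0(U)$ of rank zero with $c_1(x)=c_2(x)=0$. Since $R$ is Cohen--Macaulay of dimension three, $H^1(\cO)$ vanishes on small punctured Stein neighbourhoods of $0$. So $c_1:\Pic(U)\to H^2(\Sigma,\ZZ)$ is injective, and $\det x$ is trivial.

By \ref{sss:codim2}, $x$ is then the class of a cycle $z\in\CH^2(U)=A_1(R)$. Under $H^4(\Sigma,\ZZ)=H_1(\Sigma,\ZZ)$ one has $c_2(x)=-h(z)$. Hence $z=0$ by Theorem~\ref{thm:main}.
\end{proof}

On a surface with rational singularities, a line bundle on the smooth locus extends to the whole surface exactly when it is topologically trivial on the links. In dimension three we get the following.

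\begin{cor}\label{cor:perfect}
Let $Y$ be a quasi-projective complex threefold with isolated rational singularities. A perfect complex $P$ on $Y_{reg}$ extends to a perfect complex on $Y$ if and only if $c_1(P)$ and $c_2(P)$ vanish in the integral cohomology of the link of every singular point.
\end{cor}

\begin{proof}
By \cite[5.2.2]{TT}, $P$ extends if and only if its class comes from $K_0(Y)$. This means that its boundary in $\bigoplus_yK_{-1}(Y\text{ on }y)$ vanishes, where $y$ runs over the singular points.

These groups do not change if $Y$ is replaced by the spectrum of the analytic local ring at $y$ \cite[7.1]{TT}. The group $K_0$ of that ring is $\ZZ$. So the condition says that on each punctured spectrum the class of $P$ is a multiple of $[\cO]$. Now apply Corollary~\ref{cor:chern}.
\end{proof}

\begin{exam}
(1) For an isolated quotient singularity $\CC^3/G$, with $G$ acting freely outside the origin, the fibre $E$ is simply connected. We recover $A_1(R)\cong H_1(S^5/G,\ZZ)=G/[G,G]$.

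(2) Let $Y$ be a fake projective plane, and let $\ell$ be the ample generator of its N\'eron--Severi group modulo torsion, so that $\ell^2=1$. Take $\mathcal L$ numerically equivalent to $d\ell$, with $d\ge4$. The cone is rational but not log terminal, and $A_1(R)\cong\ZZ/d$. This is a proper subgroup of $H_1(\Sigma,\ZZ)$ whenever $H_1(Y,\ZZ)\ne0$. So, in contrast with surfaces, a homology class of the link need not be represented by a curve.
\end{exam}

\begin{rem}
Theorem~\ref{thm:main} covers all isolated analytic rational singularities of dimension three. For non-isolated ones we use that the germ is algebraic. Also, the theorem concerns the class of a curve and not its delta invariant. The formulae of \cite{CLMN} rely on adjunction for divisors, and we do not claim an analogue of them here.
\end{rem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The map $h$ is onto, because transversal curvettes give the standard basis of $L'$. By Lemma~\ref{lem:A1}(b) and Theorem~\ref{thm:res}(c), it suffices to prove injectivity for $R=R^h$, which we assume from now on.

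\subsection{Finiteness}\label{ss:finite}
Let $N\subset\CH^2(\tX_R)$ be the subgroup of classes having degree zero on every $E_v$. Let $J\subset N$ be the image of
\[
\textstyle\bigoplus_v\Pic^0(E_v)\subset\bigoplus_v\CH_1(E_v)\to\CH^2(\tX_R).
\]

\begin{lemma}\label{lem:NJ}
The group $N/J$ is finite.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hodge}(a) and Theorem~\ref{thm:bloch}, $r$ maps $N$ into $\bigoplus_w\CH_0(E_w)_0=\bigoplus_w\Alb(E_w)(\CC)$.

Take $\xi\in\Pic^0(E_v)$. For $w\neq v$, the $w$-component of $r(\xi)$ is the push-forward to $E_w$ of $\xi|_{E_v\cap E_w}$. For $w=v$ it is the product of $\xi$ with the first Chern class of the normal bundle of $E_v$. These operations are algebraic correspondences, so they define a homomorphism of abelian varieties
\[
\textstyle\prod_v\Pic^0(E_v)\to\prod_w\Alb(E_w).
\]
On first rational homology it induces the map $\bigoplus H^1(E_v,\QQ)\to\bigoplus H^3(E_w,\QQ)$ given by the same formulae. This is the isomorphism of Lemma~\ref{lem:hodge}(c). So the homomorphism is an isogeny, and $r(J)=r(N)$.

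Thus $N=J+\ker r$, and $\ker r$ is finite by Theorem~\ref{thm:res}(a).
\end{proof}

The image of $\CH_1(E)$ in $\CH^2(\tX_R)$ contains $J$. By \ref{sss:link}, it maps to a subgroup of finite index of $\CH^2(\tX_R)/N=L'$. So Lemmas~\ref{lem:NJ} and~\ref{lem:A1}(b) show that \emph{$A_1(R)$ is finite}.

\subsection{The third cohomology of the link is motivic}
Put $U=\tX_R\setminus E$, so that $\CH^2(U)=A_1(R)$. The scheme $U$ is the limit of the smooth varieties $U_\beta=(\tX\times_XX_\beta)\setminus E$, where $X_\beta$ runs over the affine \'etale neighbourhoods of $0$ having a single point over $0$. Set $M^i(U,A)=\varinjlim M^i(U_\beta,A)$. Then $M^4(U,\ZZ)=\CH^2(U)$.

Restricting cycle classes to a small analytic neighbourhood of $E$ gives maps $M^i(U,A)\to H^i(\tS,A)$. By the comparison theorem between \'etale and analytic direct images, $\varinjlim H^i(U_\beta^{an},\ZZ/m)=H^i(\tS,\ZZ/m)$. Hence, by \ref{sss:MS},
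\begin{equation}\label{eq:inj}
M^3(U,\QQ/\ZZ)\to H^3(\tS,\QQ/\ZZ)\quad\text{is injective.}
\end{equation}

\begin{lemma}\label{lem:H3}
The map $M^3(U,\ZZ)\to H^3(\tS,\ZZ)$ has finite cokernel.
\end{lemma}

\begin{proof}
The localization sequence and \eqref{eq:top} form a commutative diagram with exact rows
\[
\begin{array}{ccccc}
M^3(U,\ZZ)&\longrightarrow&\CH_1(E)&\longrightarrow&\CH^2(\tX_R)\\
\downarrow&&\downarrow&&\downarrow\\
H^3(\tS,\ZZ)&\xrightarrow{\ \partial\ }&H_2(E,\ZZ)&\longrightarrow&L'.
\end{array}
\]
Let $a\in H^3(\tS,\ZZ)$. We may replace $a$ by a positive multiple whenever we wish. By Lemma~\ref{lem:hodge}(a), we may assume that $\partial a$ is the class of some $z\in\CH_1(E)$. The image of $z$ in $\CH^2(\tX_R)$ lies in $N$, and by Lemma~\ref{lem:NJ} we may assume that it lies in $J$.

Subtracting from $z$ a cycle that comes from $\bigoplus\Pic^0(E_v)$ does not change its class in $H_2(E,\ZZ)$. So we may assume that $z$ vanishes in $\CH^2(\tX_R)$. Then $z$ lifts to $M^3(U,\ZZ)$, and the image $a'$ of this lift satisfies $\partial a'=\partial a$. By Lemma~\ref{lem:hodge}(c) and \eqref{eq:top}, the kernel of $\partial$ is finite. Hence a positive multiple of $a$ lies in the image of $M^3(U,\ZZ)$. Since $H^3(\tS,\ZZ)$ is finitely generated, the lemma follows.
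\end{proof}

\subsection{Injectivity}
The coefficient sequences give a commutative diagram with exact rows
\[
\begin{array}{ccccccc}
M^3(U,\ZZ)\otimes\QQ/\ZZ&\to&M^3(U,\QQ/\ZZ)&\to&\CH^2(U)_{tors}&\to&0\\
\downarrow&&\downarrow&&\downarrow&&\\
H^3(\tS,\ZZ)\otimes\QQ/\ZZ&\to&H^3(\tS,\QQ/\ZZ)&\to&H^4(\tS,\ZZ).&&
\end{array}
\]
The left vertical map is onto by Lemma~\ref{lem:H3}, since $\QQ/\ZZ$ is divisible. The middle one is injective by \eqref{eq:inj}. Therefore the right one is injective.

By \S\ref{ss:finite}, $\CH^2(U)_{tors}$ is the whole of $A_1(R)$. Under $H^4(\tS,\ZZ)=H_1(\Sigma,\ZZ)$, the right vertical map is $h$. So $h$ is injective, and Theorem~\ref{thm:main} is proved.\qed

\begin{thebibliography}{99}

\bibitem{Art} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

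\bibitem{Blo} S. Bloch, \emph{Algebraic cycles and higher $K$-theory}, Adv. Math. 61 (1986); \emph{Algebraic cycles and the Beilinson conjectures}, Contemp. Math. 58 (1986); \emph{The moving lemma for higher Chow groups}, J. Algebraic Geom. 3 (1994).

\bibitem{BKL} S. Bloch, A. Kas, D. Lieberman, \emph{Zero cycles on surfaces with $p_g=0$}, Compositio Math. 33 (1976).

\bibitem{BPS} A. Burke, M. Popa, W. Shen, \emph{Negative $K$-theory, motivic cohomology, and Hodge theory}, arXiv:2607.12672.

\bibitem{Cis} D.-C. Cisinski, \emph{Descente par \'eclatements en $K$-th\'eorie invariante par homotopie}, Ann. of Math. 177 (2013).

\bibitem{CLMN} J.I. Cogolludo-Agust\'in, T. L\'aszl\'o, J. Mart\'in-Morales, A. N\'emethi, \emph{Local invariants of minimal generic curves on rational surfaces}, arXiv preprint, May 2020.

\bibitem{CTSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, C. Soul\'e, \emph{Torsion dans le groupe de Chow de codimension deux}, Duke Math. J. 50 (1983).

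\bibitem{CHSW} G. Corti\~nas, C. Haesemeyer, M. Schlichting, C. Weibel, \emph{Cyclic homology, cdh-cohomology and negative $K$-theory}, Ann. of Math. 167 (2008).

\bibitem{CHW} G. Corti\~nas, C. Haesemeyer, C. Weibel, \emph{$K$-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst}, J. Amer. Math. Soc. 21 (2008).

\bibitem{DITV} H. Dao, O. Iyama, R. Takahashi, C. Vial, \emph{Non-commutative resolutions and Grothendieck groups}, J. Noncommut. Geom. 9 (2015).

\bibitem{EW} H. Esnault, O. Wittenberg, \emph{On the cycle class map for zero-cycles over local fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem{GL} T. Geisser, M. Levine, \emph{The Bloch--Kato conjecture and a theorem of Suslin--Voevodsky}, J. Reine Angew. Math. 530 (2001).

\bibitem{HMW} J. Herzog, E. Marcos, R. Waldi, \emph{On the Grothendieck group of a quotient singularity defined by a finite abelian group}, J. Algebra 149 (1992).

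\bibitem{HN} J. Huryn, W.C. Newman, \emph{On the torsion in the Chow motive of an Enriques surface}, arXiv:2609.04360.

\bibitem{KEW} M. Kerz, H. Esnault, O. Wittenberg, \emph{A restriction isomorphism for cycles of relative dimension zero}, Camb. J. Math. 4 (2016).

\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{Kov} S. Kov\'acs, \emph{Rational, log canonical, Du Bois singularities: on the conjectures of Koll\'ar and Steenbrink}, Compositio Math. 118 (1999).

\bibitem{Kur} K. Kurano, \emph{Numerical equivalence defined on Chow groups of Noetherian local rings}, Invent. Math. 157 (2004).

\bibitem{Lip} J. Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES 36 (1969).

\bibitem{MS} A. Merkurjev, A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

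\bibitem{Mum61} D. Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES 9 (1961).

\bibitem{Mum68} D. Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1968).

\bibitem{MOP} M. Musta\c{t}\u{a}, S. Olano, M. Popa, \emph{Local vanishing and Hodge filtration for rational singularities}, J. Inst. Math. Jussieu 19 (2020).

\bibitem{OAI} OpenAI, \emph{Bloch's conjecture for surfaces with $p_g=0$}, preprint, 24 September 2026, github.com/openai/math, entry 040.

\bibitem{PS} N. Pavic, E. Shinder, \emph{$K$-theory and the singularity category of quotient singularities}, Ann. $K$-Theory 6 (2021).

\bibitem{Pop} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986).

\bibitem{SS} S. Saito, K. Sato, \emph{A finiteness theorem for zero-cycles over $p$-adic fields}, Ann. of Math. 172 (2010).

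\bibitem{Ste} J. Steenbrink, \emph{Vanishing theorems on singular spaces}, Ast\'erisque 130 (1985).

\bibitem{vSS} D. van Straten, J. Steenbrink, \emph{Extendability of holomorphic differential forms near isolated hypersurface singularities}, Abh. Math. Sem. Univ. Hamburg 55 (1985).

\bibitem{TT} R. Thomason, T. Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990.

\bibitem{Wei} C. Weibel, \emph{Homotopy algebraic $K$-theory}, Contemp. Math. 83 (1989).

\end{thebibliography}

\end{document}
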